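\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Mating neutral and Thurston quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quadratic polynomial with a fixed Siegel disk of any rotation number is mateable with every postcritically finite quadratic polynomial, provided that its Julia set is locally connected. For all other irrational rotation numbers, including those of Cremer polynomials, the mating exists outside a set of external angles of Hausdorff dimension zero.
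\end{abstract}

\maketitle

\section{Introduction}

\subsection{Neutral quadratic polynomials and Thurston quadratic polynomials}
For an irrational number $\theta=[0;a_1,a_2,\dots]$ let
$$P_\theta(z)=e^{2\pi i\theta}z+z^2,$$
and let $x_\theta$ be the critical point. The Julia set $J(P_\theta)$ is locally connected when $\theta$ is of bounded type \cite{Pet96}, and more generally when $\log a_n=O(\sqrt n)$, which holds for almost every $\theta$ \cite{PZ04}. It is not always so: local connectivity forces the origin to be the center of a Siegel disk bounded by a Jordan curve through $x_\theta$ (see \cite[\S18]{Mil06}).

Let $X_\theta$ be the filled postcritical set of $P_\theta$, known as the \emph{Mother Hedgehog}. In the locally connected case it is the closed Siegel disk. We use the following results of Dudko and Lyubich (see \cite{DL22}, and \cite[\S1.3.2]{DLi26} with the references there). For every irrational $\theta$, the set $X_\theta$ is a full continuum containing $0$ and $x_\theta$, and $P_\theta$ maps it homeomorphically onto itself. It depends continuously on $\theta\in\R\setminus\Q$ in the Hausdorff metric.

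Let $P_c(z)=z^2+c$ be of Thurston type, that is, with a finite postcritical set $A$. Its Julia set is locally connected, and the number of rays landing at a point is uniformly bounded. If $0$ is strictly preperiodic, put $\Delta=A$. If $0$ is periodic, let $\Delta$ be the union of the closed disks of B\"ottcher radius $1/2$ about the points of $A$.

\subsection{Mating: definitions and the main results}
Add a circle at infinity to each of the two dynamical planes, and glue the direction $t$ of the first to the direction $-t$ of the second. The two polynomials define a branched covering $F=P_\theta\sqcup P_c$ of the resulting sphere $S^2$, the \emph{formal mating}. If the external ray $R_t(P_\theta)$ lands, the closure of $R_t(P_\theta)\cup R_{-t}(P_c)$ is an arc $R_t$, a \emph{joined ray}. Two points are \emph{ray equivalent} if they coincide or are connected by finitely many joined rays.

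\begin{defi}\label{equiv}
A \emph{combinatorial equivalence} between $F$ and a rational map $G$ is a pair of orientation preserving homeomorphisms $\phi_0,\phi_1:S^2\to\EC$, isotopic rel $X_\theta\cup\Delta$, such that $G\circ\phi_1=\phi_0\circ F$. We also require $\phi_0$ to be quasiconformal near $X_\theta$ and conformal in the interior of $X_\theta\cup\Delta$.
\end{defi}

Lifting the isotopy gives homeomorphisms $\phi_n$ with $G\circ\phi_{n+1}=\phi_n\circ F$ and $\phi_{n+1}=\phi_n$ on $F^{-n}(X_\theta\cup\Delta)$.

\begin{defi}\label{mating}
Suppose that $J(P_\theta)$ is locally connected. We call $G$ the \emph{mating} of $P_\theta$ and $P_c$ if, for some combinatorial equivalence, the $\phi_n$ converge uniformly to a map $\Phi$ which is conformal in the interiors of $K(P_\theta)$ and $K(P_c)$, and $\Phi(x)=\Phi(y)$ exactly when $x$ and $y$ are ray equivalent.
\end{defi}

Then $G\circ\Phi=\Phi\circ F$, the images of the two filled Julia sets cover $\EC$, and $\diam\phi_n(R_t)\to0$. So $G$ is a mating in the sense of Fu and Zhang \cite{FZ24}, slow-mating property included. They proved that the mating exists when $\theta$ is of bounded type. We remove the arithmetic hypothesis.

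\begin{main}
Let $\theta$ be any irrational number such that $J(P_\theta)$ is locally connected, and let $P_c$ be postcritically finite. Then $P_\theta$ and $P_c$ are mateable in the sense of Definition \ref{mating}.
\end{main}

Local connectivity is part of the definition of mating, so this is the whole range of $\theta$ for which the question makes sense. Without it, the gluing can still be carried out along almost all rays.

\begin{thm}\label{general}
Let $\theta$ be any irrational number and let $P_c$ be postcritically finite. Then $F$ is combinatorially equivalent to a quadratic rational map $G$, unique up to M\"obius conjugacy, and there is a set $\Theta\subset\R/\Z$ with the following properties.
\begin{enumerate}
\item $\Theta$ contains $\Q/\Z$, and its complement has Hausdorff dimension zero.
\item The rays $R_t(P_\theta)$ with $t\in\Theta$ land, at distinct points.
\item Let $S^*$ be the union of the interiors of $K(P_\theta)$ and $K(P_c)$ and of the joined rays $R_t$, $t\in\Theta$. Then $F(S^*)=S^*$, and there is a continuous map $\Phi:S^*\to\EC$, conformal in the two interiors, such that $G\circ\Phi=\Phi\circ F$. For $x,y\in S^*$, we have $\Phi(x)=\Phi(y)$ exactly when $x$ and $y$ are ray equivalent within $S^*$.
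\end{enumerate}
\end{thm}

Here $\Phi$ is a limit of the semi-conjugacies of bounded type matings. We do not claim that it is the limit of the $\phi_n$. Nor do we treat partners $P_c$ with an infinite critical orbit.

The proof has two main steps. In Section 2 we show that the Siegel disks of the bounded type matings approximating $\theta$ are uniformly quasiconformal copies of those of the polynomials. This rests on the a priori bounds of Dudko, Luo and Lyubich \cite{DLuL25}, and it produces $G$. In Sections 3 and 4 we transfer the shrinking of pullbacks from $P_\theta$ to $G$ by a pullback argument, which uses no arithmetic. It replaces the bounded type contraction lemma of \cite{WYZZ} used in \cite{FZ24}. Section 5 proves Theorem \ref{general}.

\subsection{Earlier results}
Rees, Shishikura and Tan proved that two postcritically finite quadratic polynomials are mateable unless they lie in conjugate limbs \cite{Ree92,Shi00,Tan92}. Ha\"issinsky and Tan extended this to geometrically finite polynomials \cite{HT04}, which covers rational $\theta$. For $\theta$ of bounded type, Yampolsky and Zakeri mated $P_\theta$ with non-conjugate bounded type Siegel polynomials and with $z^2-2$ \cite{YZ01}. Yang treated the partner $z^2-1$ \cite{Yan15}, and Fu and Yang treated partners with a parabolic fixed point \cite{FY23}. The closest result is \cite{FZ24}. From it we use only the construction of the candidate map for bounded type, which is an application of Zhang's theorem \cite{Zha22}.

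Several of our methods have predecessors. Dudko and Luo \cite{DLu25} use the bounds of \cite{DLuL25} to prove compactness of families of rational maps. The comparison of circle maps in \S2.3 follows the scheme of Herman, \'Swi\k{a}tek and Yoccoz (see \cite{dFdM99}). It was adapted to the external maps of Siegel disks in \cite{AL22,DLi26}. Quasiconformal equivalences between neutral renormalization towers, and a pullback argument for them, appear in \cite{DLiL26}. Graphs made of drop-chains come from \cite{YZ01,FZ24}.

\section{The candidate rational map}

From now on $P=P_\theta$, $Q=P_c$ and $X=X_\theta$. The sets corresponding to $X,A,\Delta$ in the plane of $G$ are denoted by $X_G,A_G,\Delta_G$.

\begin{thm}\label{candidate}
For every irrational $\theta$, the map $F$ is combinatorially equivalent to a quadratic rational map $G$, which is unique up to M\"obius conjugacy.
\end{thm}

If $c=0$ we can take $G=P$. In the construction we therefore assume $c\ne0$, so that $A$ has at least two points.

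\subsection{Approximation by bounded type}
Put $\theta_k=[0;a_1,\dots,a_k,1,1,\dots]$, and write $P_k,X_k,F_k$ for the corresponding objects. By \cite[Lemma 2.2]{FZ24}, $F_k$ is equivalent to a quadratic rational map $G_k$ as in Definition \ref{equiv}, except possibly for quasiconformality near $X_k$. (The conformal disks of that lemma can be made to contain $\Delta$ by lifting the equivalence finitely many times.) The closed Siegel disk $X_{G_k}$ is a quasi-disk \cite{Zha11}. Normalize
\begin{equation}\label{normal}
G_k(z)=\frac1{\lambda_k}\Big(z+b_k+\frac1z\Big),\qquad\lambda_k=e^{2\pi i\theta_k},
\end{equation}
so that the Siegel disk is centered at $\infty$ and has the critical point $1$ on its boundary. Let $w_k=G_k(-1)$, and let $A_k$ be the finite orbit of $w_k$.

\begin{lem}\label{algebraic}
The sequence $b_k$ is bounded. Let $G$ be the limit of a subsequence of $G_k$. Then $1\in J(G)$ has an infinite orbit, and distinct points of $A_k$ have distinct limits. Every cycle of $G$ is repelling, except $\infty$ and a possible cycle containing $-1$.
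\end{lem}

\begin{proof}
If $b_k\to\infty$, then $G_k^n(-1)/b_k\to\lambda^{-1}+\dots+\lambda^{-n}$, where $\lambda=e^{2\pi i\theta}$. These numbers are distinct, which contradicts the fixed relation $G_k^i(-1)=G_k^j(-1)$. So $b_k$ is bounded. The same computation shows that, for the multiplier $\lambda$, the relation has only finitely many solutions $b$.

The number of non-repelling cycles which are not super-attracting is at most the number of infinite critical orbits \cite{Eps99}. Hence $1$ has an infinite orbit, and $\infty$ is the only such cycle. The Cremer point or Siegel boundary is accumulated by the orbit of $1$, so $1\in J(G)$.

If $-1$ is periodic for $G$, then $G_k$ has a nearby attracting cycle. It attracts no infinite critical orbit, so it is super-attracting and equals $A_k$. There is no collision in this case. Otherwise, suppose that two points of $A_k$ have the same limit. If their orbits merge, the last distinct pair converges to a critical point in the orbit of $G(-1)$, which we have excluded. If they do not merge, two periodic points collide and $G$ has a parabolic cycle, which is also excluded.
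\end{proof}

\subsection{A bound for the width}
Let $f$ be either $G_k$ or $P_k$. Let $X_f$ be its closed Siegel disk and $W=\EC\setminus X_f$. Put $\Sigma=W\setminus A_k$ in the first case and $\Sigma=\{|z|<4\}\setminus X_f$ in the second. Then $f^{-1}(\Sigma)\subset\Sigma$. The covering of $\Sigma$ associated with $\partial X_f$ is an annulus, whose inner boundary we identify with $\partial X_f$. Its \emph{width} $\kappa$ is the reciprocal of its modulus.

For an interval $I\subset\partial X_f$, let $\|I\|$ be its length in the rotation coordinate $\R/\Z$. Put $\ell_m=|q_m\theta_k-p_m|$, where $p_m/q_m$ are the convergents of $\theta_k$. An interval has \emph{level $m$} if $\|I\|=\ell_m$. Then $3I$ denotes its union with the two adjacent intervals of level $m$.

\begin{thm}[Dudko--Luo--Lyubich \cite{DLuL25}]\label{DLL}
There is an absolute constant $C$ such that, for every interval $I$ of level $m$, the following holds in the covering annulus.
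\begin{enumerate}
\item The curves joining $I$ to the outer boundary or to $\partial X_f\setminus3I$ have extremal width at most $C(\ell_m\kappa+1)$.
\item If $\ell_{m+1}\kappa\ge C$, the curves joining $I$ to the outer boundary have extremal width at least $\ell_m\kappa/C$.
\end{enumerate}
\end{thm}

These are the bounds of \cite[Theorems 1.1--1.3]{DLuL25}: see the remark after Theorem 1.2 for (1), and case (C) for (2). They apply to the quadratic-like restriction of $P_k$. They apply to $G_k$ through \cite[Proposition 2.3]{DLuL25}, with the forward invariant set $X_f\cup A_k$. The local saturation required there holds because the preimage of a thin Jordan neighborhood of $X_f$ is a Jordan neighborhood of $X_f$ disjoint from $A_k$.

Let $\rho:S=\{0<\im z<1/\kappa\}\to\Sigma$ be the universal covering, chosen so that it induces a homeomorphism $\R/\Z\to\partial X_f$. The map $f|\partial X_f$ lifts to a homeomorphism $g$ of $\R$. We write $|I|$ for Euclidean length in $\R$. Let $v_j$ be the $j$-th image of the critical point on $\partial X_f$.

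Suppose that an open interval $J\subset\R$ contains no lift of $v_1,\dots,v_n$. Since $f^n:f^{-n}(\Sigma)\to\Sigma$ is a covering, $g^{-n}|J$ extends to a holomorphic map
\begin{equation}\label{branch}
\Lambda:S\to S,\qquad f^n\circ\rho\circ\Lambda=\rho .
\end{equation}
It continues across $J$ by reflection.

\begin{lem}\label{width}
The width $\kappa$ is bounded independently of $k$.
\end{lem}

\begin{proof}
This is clear for $P_k$. Suppose that $\kappa\to\infty$ along a subsequence of the $G_k$. In this proof we rescale $S$ to height $1$, so the period is $\kappa$. The curves joining an interval $I$ to the outer boundary have width $|I|+O(1)$. So by Theorem \ref{DLL} there is $C$ such that, for each $\eta>0$ and all large $k$,
\begin{equation}\label{equi}
\|I\|/C\le|I|/\kappa\le C\|I\|\qquad\text{whenever }\|I\|\ge\eta .
\end{equation}

\textbf{Step 1.} Fix $n$. We claim that for all $x$ outside a set of length $o(\kappa)$ per period,
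\begin{equation}\label{typical}
f^n\big(\rho(x+i/2+o(1))\big)=\rho\big(g^n(x)+i/2+o(1)\big).
\end{equation}
Remove the $\sqrt\kappa$-neighborhoods of the lifts of $v_1,\dots,v_n$. By \eqref{equi}, these neighborhoods and their images under $g^{-n}$ have length $o(\kappa)$. The reflected map \eqref{branch} takes values in $\{|\im z|<1\}$, so the Schwarz lemma gives $(g^{-n})'\le1+o(1)$ on the remaining set. The integral of $(g^{-n})'$ over one period of that set is $\kappa-o(\kappa)$. Hence $(g^{-n})'=1+o(1)$ outside a set of length $o(\kappa)$, whose image also has length $o(\kappa)$.

At any such point $y$, the equality case of the Schwarz lemma shows that $\Lambda(y+z)-\Lambda(y)\to z$ locally uniformly in the strip. By Hurwitz's theorem, \eqref{typical} holds for $x=\Lambda(y)$.

\textbf{Step 2.} The closed geodesic of $\Sigma$ around $X_f$ has length $\pi\kappa$. Compare it with the curve at distance $1$ from the hyperbolic convex hull of $A_k$ in $W$. This shows that the hyperbolic diameter of $A_k$ in $W$ is at least a constant times $\kappa$.

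Choose a conformal map $\chi:S\to W$ sending the middle line through two points of $A_k$ which realize this diameter. The real parts of the points of $\chi^{-1}(A_k)$ leave a gap of length $L\ge\kappa/C'$, say $(0,L)$. The rectangle $(0,L)\times(0,1)$ contains no point of $\chi^{-1}(A_k)$, and it has such points on both sides.

Lift $\chi$ on this rectangle to a map $\tilde\chi$ into $S$ which sends the bottom side to $\R$. The vertical arcs separate $A_k$, so the top side goes to $\R+i$. Thus $\im(\tilde\chi(z)-z)$ is a bounded harmonic function vanishing on the horizontal sides, and it is exponentially small away from the ends. The same argument applies with the top side sent to $\R$. We obtain $x_0,y_0\in\R$ such that, for $s\in[L/4,3L/4]$,
\begin{equation}\label{twosides}
\chi(s+i/2)=\rho(x_0+s+i/2+o(1))=\rho(y_0-s+i/2+o(1)).
\end{equation}

\textbf{Step 3.} Since $\theta$ is irrational, \eqref{equi} gives $n$ and $\delta>0$ such that, for large $k$, the map $g^n$ moves every point to the right by an amount in $[\delta\kappa,L/8]$ modulo $\kappa$. Choose $s\in[3L/8,5L/8]$ such that \eqref{typical} holds at both $x_0+s$ and $y_0-s$. By \eqref{twosides}, the point $f^n(\chi(s+i/2))$ is at hyperbolic distance $o(1)$ in $W$ from both $\chi(s+d+i/2)$ and $\chi(s-d'+i/2)$, where $d,d'\ge\delta\kappa$. These two points are at distance $\pi(d+d')\to\infty$, a contradiction.
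\end{proof}

\subsection{Comparison of the Siegel disks}
We return to period $1$. In this subsection $k$ is large, and the constants may depend on $\theta$ and $Q$ but not on $k$.

The lower half of $S/\Z$ embeds in $\Sigma$, as the funnel bounded by the closed geodesic. By Lemma \ref{width} it has definite modulus. Hence $A_k$ has bounded hyperbolic diameter in $W$. Also, by reflection and Koebe's theorem, $|I|$ is comparable with the harmonic measure $\omega(I)$ in $W$, seen from $w_k$ for $G_k$ and from $\infty$ for $P_k$.

Let $\mathcal Q_m$ be the partition of $\R$ by the lifts of $v_1,\dots,v_{q_m}$. Its atoms satisfy $\|I\|=\ell_{m-1}$ or $\|I\|=\ell_{m-1}+\ell_m$. Each atom is a union of consecutive atoms $J_1,\dots,J_a$ of $\mathcal Q_{m+1}$. All of these have level $m$, except the last one, for which $\|J_a\|=\ell_m+\ell_{m+1}$. Fix $m_0$ with $\ell_{m_0-1}<1/4$.

\begin{lem}\label{real}
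The atoms of $\mathcal Q_{m_0}$ have length $\asymp1$. For $m\ge m_0$, adjacent atoms of $\mathcal Q_m$ have comparable lengths, and
\begin{equation}\label{yoccoz}
|J_j|\asymp\frac{|I|}{\min(j,a+1-j)^2}.
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} The map $f:f^{-1}(W)\to W$ is a double covering of disks, branched at the second critical point. So the harmonic measure of $g^{-1}(I)$ in $W$, seen from that critical point, is at least $\omega(I)/2$. For $G_k$, that point is at bounded hyperbolic distance from $A_k$, because $A_k$ has bounded diameter and $f(A_k)\subset A_k$. In both cases $|g^{-1}(I)|\ge|I|/C$.

Cut the circle into pieces with $\|\cdot\|\le\eta/3$. One of them has definite length, and a bounded number of pullbacks carries it into any given interval with $\|I\|\ge\eta$. So $|I|$ is bounded below in terms of $\eta$. This proves the first assertion.

Let $I,I'$ be adjacent intervals of level $m\ge m_0-1$. The complement of $3I$ has definite length. If $|I'|/|I|$ were small, the semicircles centered in $I'$ would form a wide family joining $I$ to that complement, contrary to Theorem \ref{DLL}(1). Thus
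\begin{equation}\label{adjacent}
\text{adjacent intervals of the same level have comparable lengths.}
\end{equation}
The second assertion follows.

\textbf{Step 2.} Let $\Lambda$ be the lift of $f^{-q_m}|\partial X_f$ which moves points by $\ell_m$ in the rotation coordinate. Let $x$ be an endpoint of $\mathcal Q_m$, and put $\delta=|\Lambda(x)-x|$. Let $r$ be the length of the shorter atom at $x$, reduced by a bounded factor so that $\rho$ is injective on the upper half of $\{|z-x|<r\}$. We claim that $r\le C\delta$.

By \eqref{adjacent}, $|\Lambda(x\pm s)-\Lambda(x)|\asymp s$ for $C\delta\le s\le r$. Let $\Lambda^+$ and $\Lambda^-$ be the extensions \eqref{branch} from the right and from the left of $x$. The point $\rho(\Lambda(x))$ is critical for $f^{q_m}$, so they come from different inverse branches. On the half-disk they are therefore injective and have disjoint images.

After reflection, $\Lambda^+-\Lambda(x)$ maps the disk slit along $(x-r,x]$ into $\C\setminus(-\infty,0]$. The Schwarz lemma gives
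$$|\Lambda^+(x+se^{it})-\Lambda(x)|\asymp s\qquad(C\delta\le s\le r/2,\quad0\le t\le3\pi/4).$$
The symmetric estimate holds for $\Lambda^-$. Put $L=\log(r/\delta)$. The radial segments of these two sectors are mapped to disjoint families of total width $\frac{3\pi}{2}/(L+O(1))$. They all cross a half-annulus about $\Lambda(x)$ whose crossing family has width $\pi/(L+O(1))$. Hence $L$ is bounded above, as claimed. Together with \eqref{adjacent}, this gives $|J_1|\asymp|J_a|\asymp|I|$.

\textbf{Step 3.} For bounded $a$ this proves \eqref{yoccoz}. In general, $\Lambda$ is analytic inside $I$ and shifts the intervals $J_2,\dots,J_{a-1}$ by one place. In the coordinate $e^{\pi\kappa z}$, which has bounded distortion on $I$, it is a non-M\"obius self-map of the upper half-plane with real values on an interval. Such a map has positive Schwarzian derivative on that interval, so $\Lambda^{-1}$ has negative Schwarzian derivative.

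Yoccoz's lemma \cite[\S4 and Appendix B]{dFdM99} states that if a diffeomorphism with negative Schwarzian derivative maps each interval of a row of consecutive intervals onto the next, and the first and last are comparable with the whole row, then their lengths obey \eqref{yoccoz}. This finishes the proof.
\end{proof}

\begin{prop}\label{qc}
There are uniformly quasiconformal maps $h_k:\EC\to\EC$, with $h_k(\infty)=w_k$, which conjugate $P_k|X_k$ to $G_k|X_{G_k}$ and are conformal in the Siegel disk.
\end{prop}

\begin{proof}
Take the conformal conjugacy of the Siegel disks which matches the critical points. Let $H:\R\to\R$ be its boundary map in the coordinates $\rho$. It matches the partitions $\mathcal Q_m$. We show that it is uniformly quasisymmetric.

Let $J,J'$ be adjacent intervals of equal length. Let $m\ge m_0$ be the last index for which $J\cup J'$ contains no atom of $\mathcal Q_m$, and put $m=m_0$ if there is none. Every atom of $\mathcal Q_{m+1}$ meeting $J\cup J'$ has length at most $C|J|$, because it lies in $J\cup J'$ or is adjacent to an atom which does. Passing from $\mathcal Q_n$ to $\mathcal Q_{n+2}$ divides every atom, so it reduces lengths by a definite factor. Hence, for a bounded $N$, the atoms $T$ of $\mathcal Q_{m+N}$ meeting $J\cup J'$ are shorter than $|J|/3$.

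These atoms lie in two adjacent atoms of $\mathcal Q_m$, or else $m=m_0$. By Lemma \ref{real} for both maps, the ratios $|H(T)|/|T|$ are all comparable. Therefore $|H(J)|\asymp|H(J')|$.

So the boundary map is uniformly quasisymmetric with respect to the harmonic measures. It extends to a uniformly quasiconformal map between the exteriors, sending $\infty$ to $w_k$. Quasi-circles are removable, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{candidate}}
\textbf{Existence.} Pass to a subsequence with $G_k\to G$. The points $\infty,1,w_k$ have distinct limits, so we may assume that $h_k$ converges to a quasiconformal map $h$. Since $X_k\to X$, the map $h$ conjugates $P|X$ to $G$ on $X_G=h(X)$. If $P$ has a Siegel disk, the Brjuno sums of $\theta_k$ converge to that of $\theta$. Then the conformal radii converge \cite{BC06}, and $h$ is conformal in the Siegel disk.

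The sets $A_k$ have bounded hyperbolic diameter in $\EC\setminus X_{G_k}$ and contain $h_k(\infty)$. So their limit $A_G$ is disjoint from $X_G$. In the periodic case the B\"ottcher disks converge too, and $\Delta_G\cap X_G=\emptyset$.

By Lemma \ref{algebraic} we can choose orientation preserving homeomorphisms $\xi_k:S^2\to\EC$, converging uniformly to a homeomorphism $\xi$, which equal $h_k$ on a fixed neighborhood of $X$ and equal the conjugacy to $G_k$ on $\Delta$. They match the critical values. So they have lifts $\tilde\xi_k\to\tilde\xi$ with $G_k\tilde\xi_k=\xi_kF_k$ and $\tilde\xi_k=\xi_k$ on $X_k$. It remains to correct the isotopy class.

The known equivalence between $F_k$ and $G_k$ is isotopic rel $X_k\cup\Delta$ to $\xi_k\mu_k$, where the homeomorphism $\mu_k$ is the identity on $\Delta$ and on the whole $P$-hemisphere. Let $\tilde\mu_k$ be the lift of $\mu_k$ which is the identity on that hemisphere. It is the same for $F_k$ and for $F$. Lifting the isotopy gives
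$$\tilde\xi_k\tilde\mu_k\simeq\xi_k\mu_k\quad\text{rel }X_k\cup\Delta .$$
In particular $F_k$ and $G_k$ are equivalent in the full sense of Definition \ref{equiv}. On each component of $\Delta$, the map $\tilde\mu_k$ is $z\mapsto\pm z$. So we may assume that $\tilde\mu_k|\Delta$ is independent of $k$. With $\Delta'=\tilde\mu_k(\Delta)$, we have
\begin{equation}\label{iso}
u_k:=\xi_k^{-1}\tilde\xi_k\simeq\mu_k\tilde\mu_k^{-1}\quad\text{rel }X_k\cup\Delta'.
\end{equation}

Let $\chi_k:\{|z|>1\}\to\C\setminus X_k$ be the Riemann map with positive derivative at infinity, extended by the identity to the $Q$-hemisphere. It converges to the corresponding map $\chi$ for $X$. The maps $\hat u_k=\chi_k^{-1}u_k\chi_k$ are uniformly quasiconformal in a fixed collar of the unit circle, and they are the identity on the circle. So they converge, uniformly up to the circle, to $\hat u=\chi^{-1}u\chi$, where $u=\xi^{-1}\tilde\xi$. Sufficiently close homeomorphisms are isotopic. Hence for a fixed large $k$, \eqref{iso} gives
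$$\hat u\simeq\hat u_k\simeq\mu_k\tilde\mu_k^{-1}\quad\text{rel the unit circle and }\Delta'.$$

Near the circle, $\hat u$ moves points a bounded hyperbolic distance, since it is quasiconformal with identity boundary values. We can choose the isotopy with the same property. First conjugate $\hat u$ by radial translations of the collar, inserting the identity on the vacated annulus. Then continue through maps which are the identity near the circle. After conjugation by $\chi$, such an isotopy extends continuously by the identity to $X$. Thus $u\simeq\mu_k\tilde\mu_k^{-1}$ rel $X\cup\Delta'$. So $\phi_0=\xi\mu_k$ and $\phi_1=\tilde\xi\tilde\mu_k$ form a combinatorial equivalence.

\textbf{Uniqueness.} Suppose that $F$ is equivalent to both $G$ and $G'$. Composing the equivalences, and making an isotopy away from $X_G\cup\Delta_G$, we get a quasiconformal equivalence between $G$ and $G'$. Its successive lifts are uniformly quasiconformal, and they stabilize on $\bigcup_nG^{-n}(X_G\cup\Delta_G)$. By the description of the cycles in Lemma \ref{algebraic}, and since there are no Herman rings in degree two, this set contains the Fatou set. It is therefore dense, and the lifts converge to a quasiconformal conjugacy.

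Scaling its Beltrami coefficient joins $G$ to $G'$ in a holomorphic family of the form \eqref{normal}. The multiplier at $\infty$ has modulus one throughout, so it is constant. The parameter $b$ stays in a finite set, by the proof of Lemma \ref{algebraic}. Hence the family is constant.\qed

\section{Ray equivalence}

In Sections 3 and 4 we assume that $J(P)$ is locally connected, so that $X$ is a closed Jordan disk. Put
$$Y=P^{-1}(X)=X\cup X',\qquad B_n=P^{-n}(X),\qquad B=\bigcup_nB_n,$$
where $X'$ is the other closed preimage of the Siegel disk. The components of $P^{-(n-1)}(X')$ are the \emph{drops} of generation $n$. Each is attached at its \emph{root}, an iterated preimage of $x_\theta$, to its \emph{parent}, which is $X$ or a drop of smaller generation. By \cite{Zak00}, two rays land at $x_\theta$ and at each of its iterated preimages, and one ray lands at every other point of $J(P)$. The set $B\cap J(P)$ contains no preperiodic point, so the rays landing on it have irrational angles.

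\begin{lem}\label{classes}
Every nontrivial ray class is a tree made of a uniformly bounded number of joined rays, and it contains at most one point of $B$. A class with rational angles is a star centered at a point of $J(Q)$.
\end{lem}

\begin{proof}
Suppose that two joined rays connect a point $y\in J(Q)$ to $B$. Their angles are irrational, so the orbit of $y$ avoids the critical point and the two rays never merge under $F$. After iterating, they land at points $x,x'\in\partial X$ which are not iterated preimages of $x_\theta$. Each of these points receives only one ray, so $x\ne x'$.

For some $n$, the pair $P^n(x),P^n(x')$ is linked with $x,x'$ on $\partial X$. The two arcs formed by the corresponding pairs of rays must meet, and this forces $Q^n(y)=y$. Then the angles are rational, a contradiction.

So each point of $J(Q)$ is joined to $B$ by at most one ray. A path of joined rays can pass through $J(P)$ only at a point of $B$. Hence a class is a star centered in $J(Q)$, or two such stars sharing one point of $B$.
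\end{proof}

Since the classes have a bounded number of rays, ray equivalence is a closed relation. By Moore's theorem the quotient $M$ is a sphere, and the projection $\pi:S^2\to M$ is a uniform limit of homeomorphisms. We orient $M$ accordingly. The map $F$ induces a branched covering $F_M$ of $M$ of degree two. See \cite{PM12} for these facts. We identify $B$ and $\Delta$ with their images in $M$.

We say that a map $f$ \emph{shrinks} a set $U$ if the diameters of the components of $f^{-n}(U)$ tend to zero uniformly. For $f=F$, diameters are measured after applying $\pi$. The classical Shrinking Lemma \cite{LM97} gives the following statement, for any irrational $\theta$.

\begin{lem}\label{classical}
Each of $P$, $Q$ and $G$ shrinks every closed Jordan disk which contains at most one postcritical point, contains no attracting periodic point and, for $P$ and $G$, is disjoint from $X$ or $X_G$ respectively.
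\end{lem}

Indeed, the pullbacks of a slightly larger disk have degree at most two.

A \emph{cell} is a simply connected domain with locally connected boundary which is disjoint from $Y\cup\Delta$, or from the corresponding set for $G$. For $P$ we require cells to be bounded.

\begin{lem}\label{cell}
Let $U$ be a cell. If every point of $\overline U$ has a neighborhood $O$ such that $f$ shrinks $O\setminus Y$, then $f$ shrinks $U$.
\end{lem}

\begin{proof}
The Riemann map of $U$ extends continuously to the closed disk. So $U$ is a finite union of connected open sets, each contained in one of the sets $O\setminus Y$. A component of $f^{-n}(U)$ is mapped homeomorphically onto $U$. It is therefore a connected union of a bounded number of small sets.
\end{proof}

\begin{lem}\label{PF}
For $f=F$, such a neighborhood $O$ exists at every point outside the interior of $X\cup\Delta$. For $f=P$, it exists at every point of $\C$ outside the interior of $X$. In particular $P$ and $F$ shrink all cells.
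\end{lem}

\begin{proof}
For $P$, Lemma \ref{classical} leaves only the points $x\in\partial X$. Choose a ray $R$ landing on $\partial X\setminus\{x\}$, and a small disk $O$ about $x$ disjoint from $\overline R$. A component of $\C\setminus P^{-n}(X\cup R)$ contains the rays with angles in one interval of length $2^{-n}$. Its part in $K(P)$ lies in the convex hull of the landing points of the closed interval. The set $P^{-n}(O)$ has potential $O(2^{-n})$. So the continuity of the inverse B\"ottcher map up to the circle shows that $P$ shrinks $O\setminus Y$.

For $F$, this and Lemma \ref{classical} deal with all points off the equator. At a point of the equator, take the union of the open joined rays with angles in a short interval. Its pullbacks have the same form, with intervals whose lengths tend to zero. Their images under $\pi$ are therefore small.
\end{proof}

\section{The construction of the semi-conjugacy}

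Let $G$ and $\phi_n$ be given by Theorem \ref{candidate}. On $\bigcup_nF^{-n}(X\cup\Delta)$ the sequence $\phi_n$ is eventually constant at each point. Its limit $\phi$ is injective. Put $Y_G=\phi(Y)$.

\subsection{An invariant graph}
If $0$ is strictly preperiodic for $Q$, take a joined ray landing at the critical value of $Q$. If $0$ is periodic, take the internal rays of angle zero in the periodic Fatou components, and a joined ray landing at the endpoint of one of them. In both cases the forward orbit of the joined ray consists of finitely many rays $R_t$, with rational angles.

For each of them, let $\beta_t\subset K(P)$ be the arc from $X$ to the landing point of $R_t$ which crosses Fatou components along internal radii. The cut points of $K(P)$ are roots of drops, so $\beta_t$ lies in $B$ except for its last point. Let $\Gamma_F$ be the union of $Y$, $\Delta$, the arcs $\beta_t\cup R_t$, and the chosen internal rays. It is a connected finite graph with finitely many closed disks attached, and $F(\Gamma_F)\subset\Gamma_F$. Its joined rays form finitely many stars centered in $J(Q)$. By Lemma \ref{classes}, $\pi$ collapses each star and makes no other identification on $\Gamma_F$. Put $\Gamma=\pi(\Gamma_F)$.

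\begin{lem}\label{graph}
The maps $\phi_n$ converge uniformly on $\Gamma_F$. The limit equals $\psi_0\circ\pi$ for an orientation preserving homeomorphism $\psi_0:M\to\EC$.
\end{lem}

\begin{proof}
For a star with center $y$, let $\tau_n(y)$ be the tree consisting of the star, the parts of its arcs $\beta_t$ outside $B_n$, and the parts outside $F^{-n}(\Delta)$ of the internal rays ending at $y$. Then $F(\tau_{n+1}(y))\subset\tau_n(Q(y))$, and the closure of $\tau_n(y)$ avoids $X$ for large $n$. By Lemma \ref{classical}, $\diam\phi_{n+j}(\tau_n(y))\to0$ for each fixed $j\ge0$.

If $t$ has period $p$, it follows that every accumulation point of the end of $\phi(\beta_t)$ is fixed by $G^p$. The accumulation set is connected, so $\phi(\beta_t)$ lands. The same holds for the internal rays and, by taking preimages, for preperiodic $t$. All arcs belonging to $y$ land at one point $z_y$, since they meet the small connected sets $\phi_n(\overline{\tau_n(y)})$. Hence $\phi_n$ converges uniformly on $\Gamma_F$, and the limit collapses the star of $y$ to $z_y$. The point $z_y$ is a preperiodic point of $J(G)$, so it lies neither in $\phi(B)$ nor in an attracting basin.

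We check that $z_y\ne z_{y'}$ for $y\ne y'$. In the strictly preperiodic case, $z_y=\phi_0(y)$. In the periodic case, suppose $z_y=z_{y'}$. Two internal rays of $G$ then form an arc $\eta$ through this point, with both ends on $\partial\Delta_G$. If $n$ is a multiple of the period, the lift $\eta_n$ of $\eta$ by $G^n$ through this point is a subarc of $\eta$. The arc $\phi_{n+1}^{-1}(\eta_n)$ is a lift of $\phi_1^{-1}(\eta)$ by $F^n$, and its ends tend to $y$ and $y'$. Lemma \ref{PF} gives $\pi(y)=\pi(y')$, so $y=y'$.

Thus $\lim\phi_n$ and $\pi$ have the same fibers on $\Gamma_F$, and they induce an embedding of $\Gamma$ in $\EC$. Both are uniform limits of orientation preserving homeomorphisms. So the embedding respects the orientations of the disks and the cyclic orders at the vertices, and it extends to $M$.
\end{proof}

Let $\psi_{n+1}$ be the lift of $\psi_n$, that is, $G\circ\psi_{n+1}=\psi_n\circ F_M$, which agrees with $\psi_0$ on $X$. On $\Gamma$, both $\psi_0$ and $\psi_1$ are injective lifts of $\psi_0\circ F_M$. They agree on $X$, hence on $X'$, and hence on $\Gamma$ by path lifting. Therefore $\psi_{n+1}=\psi_n$ on $F_M^{-n}(\Gamma)$.

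A \emph{tile} of level $n$ is a complementary component of the $n$-th preimage of $\Gamma_F$, $\Gamma$ or $\psi_0(\Gamma)$, in $S^2$, $M$ or $\EC$ respectively. For $m\ge n$, the maps $\psi_m$ and $\psi_n$ send each tile of level $n$ onto the same tile.

The preimage under $\pi$ of a tile of $M$ is connected, so it lies in a tile of $S^2$ of the same level. The tiles of level $0$ in $S^2$ are cells. By Lemma \ref{PF}, the largest diameter $\varepsilon_n$ of a tile of level $n$ in $M$ tends to zero. Moreover
\begin{equation}\label{mesh}
\operatorname{dist}\big(\psi_n^{-1}\psi_m(x),x\big)\le\varepsilon_n\qquad(x\in M,\ m\ge n).
\end{equation}

\subsection{Shrinking near the Siegel disk}

\begin{prop}\label{shrinkG}
The map $G$ shrinks all cells.
\end{prop}

\begin{proof}
By Lemmas \ref{classical} and \ref{cell}, it suffices to find a domain $D$ which $G$ shrinks and for which $D\cup Y_G$ is a neighborhood of $X_G$.

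\textbf{Step 1. The domain.} In $M\setminus Y$, choose a crosscut with both ends on $\partial X'$ which goes once around $X$ and meets $\Gamma$ in finitely many points. Take it so close to $X$ that the domain $D_M$ which it cuts off has closure disjoint from $\Delta$. The set $D_M\cup Y$ contains the $3\varepsilon$-neighborhood of $X$ for some $\varepsilon>0$. Fix $m$ with $\varepsilon_m<\varepsilon$, and put $D=\psi_m(D_M)$.

The map $\phi_1$ is quasiconformal near $Y$. So there is a quasiconformal homeomorphism $H_0$ of $\EC$ with $H_0=\phi$ on $Y$ and $H_0(\infty)\in A_G$. Put $D'=H_0^{-1}(D)$. This is a cell for $P$, cut off by a crosscut $\alpha_0$.

Call a component of $F_M^{-N}(D_M)$, $G^{-N}(D)$ or $P^{-N}(D')$ \emph{attached} if its closure meets the closed Siegel disk. The closure of a component of $F_M^{-N}(D_M)$ is covered by a bounded number of closed tiles of level $N$. So for large $N$, the attached ones lie within $\varepsilon$ of $X$. Their images under $\psi_{m+N}$ are the attached components for $G$. By \eqref{mesh}, these lie in $D$ and their closures avoid its closed crosscut. By Lemma \ref{PF}, the same is true for $P$ and $D'$ when $N$ is large. Fix such an $N$.

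\textbf{Step 2. The first lift.} Choose a Jordan domain $V\supset Y_G\cup\overline D$ whose closure avoids $A_G$, and put $V'=H_0^{-1}(V)$. The successive preimages of $V$ and $V'$ are Jordan domains, each a double cover of the preceding one, branched over the critical value on the Siegel boundary. So $H_0$ lifts to a quasiconformal map
$$L:P^{-N}(V')\to G^{-N}(V),\qquad G^N\circ L=H_0\circ P^N,\qquad L=H_0\text{ on }Y.$$
It matches the attached components. We construct a quasiconformal homeomorphism $H_1$ of $\EC$ which equals $L$ on the attached components and $H_0$ outside $D'$.

Put $\sigma=H_0^{-1}\circ L$, and uniformize $\EC\setminus Y$ by the unit disk. Then $D'$ becomes a Jordan domain, and $\sigma$ is the identity on the circle. The attached components, with the holes which they enclose together with $Y$, lie compactly in the domain of $\sigma$. Both they and their images under $\sigma$ stay away from $\overline{\alpha_0}$. So there is a smooth crosscut $\alpha_1$, orthogonal to the circle, which cuts off a region $R\subset D'$ with the following properties: $R$ contains the attached components, $\overline R$ lies in the domain of $\sigma$, and $\overline R\cup\sigma(\overline R)$ avoids $\overline{\alpha_0}$. Let $\alpha_2$ be another smooth orthogonal crosscut, separating $\overline R\cup\sigma(\overline R)$ from $\overline{\alpha_0}$.

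Define $\hat\sigma=\sigma$ on $R$, and let $\hat\sigma$ be the identity on $Y$ and beyond $\alpha_2$. On the boundary of the quadrilateral between $\alpha_1$ and $\alpha_2$, this map is locally the restriction of a quasiconformal map: the reflection of $\sigma$ near $\overline{\alpha_1}$, and the identity elsewhere. So it extends quasiconformally to the quadrilateral. Put $H_1=H_0\circ\hat\sigma$.

Recall Rickman's lemma \cite[Lemma 2]{DH85}. If a homeomorphism is quasiconformal off a compact set, and agrees on that set with a quasiconformal map, then it is quasiconformal, and the two dilatations agree almost everywhere on the set. This shows that $H_1$ is quasiconformal.

\textbf{Step 3. The pullback argument.} Suppose that $H_j$ is defined and equals $H_0$ outside $D'$. Its lift by $P^N$ and $G^N$ equals $L$ outside $P^{-N}(D')$. Define $H_{j+1}$ to be this lift on the attached components, and $H_1$ elsewhere. It is a homeomorphism, equal to $H_0$ outside $D'$. By Rickman's lemma, the maps $H_j$ are uniformly quasiconformal. They agree on $Y$, so they are equicontinuous.

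Let $U_0=D,U_1,U_2,\dots$ be a sequence of successive pullbacks under $G^N$. If $U_1,\dots,U_j$ all lie in attached components, then by induction $U_j$ is the image under $H_j$ of a component of $P^{-jN}(D')$. Since $P$ shrinks $D'$, the diameter of such a $U_j$ tends to zero uniformly as $j\to\infty$.

Given $n$, let $j\le n$ be maximal with this property. If $j<n$, then $U_j\subset D$, and $U_{j+1}$ lies in one of the finitely many components of $G^{-N}(D)$ which are not attached. These are cells whose closures avoid $X_G$, so $G$ shrinks them. Thus $U_n$ is small when $n-j$ is large. If $n-j$ is bounded and $n$ is large, then $U_j$ is small, and so is its pullback $U_n$. Hence $G$ shrinks $D$.
\end{proof}

\subsection{Proof of the Main Theorem}
By Proposition \ref{shrinkG}, the diameters of the tiles in $\EC$ tend to zero with the level. So $\psi_n$ converges uniformly, and so does $\psi_n^{-1}$ by \eqref{mesh}. The limit $\psi$ is a homeomorphism conjugating $F_M$ to $G$. Put $\Phi=\psi\circ\pi$. Its fibers are the ray classes. It is conformal in the interior of $X\cup\Delta$, and hence in the interiors of $K(P)$ and $K(Q)$.

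It remains to show that $\phi_n\to\Phi$ uniformly. First, $\Phi=\phi$ on $B$. Indeed, suppose that they agree on $B_n$. On $B_{n+1}$ they are lifts of the same map, they agree on $X$, and they commute with the deck involutions. This suffices, because $B_{n+1}\setminus\{x_\theta\}$ has two components, exchanged by the involution.

Fix $j\ge1$ such that every tile of level $0$ in $S^2$ has a boundary point in $B_j$. Let $T\subset S^2$ be a tile of level $n$. It has a boundary point in $B_{n+j}$, where $\phi_{n+j}=\Phi$. The set $\Phi(T)$ is small by Lemma \ref{PF}. The set $\phi_{n+j}(T)$ is a pullback by $G^n$ of one of the finitely many cells $\phi_j(F^n(T))$, so it is small by Proposition \ref{shrinkG}. Therefore the distance between $\phi_{n+j}$ and $\Phi$ tends to zero uniformly on the closed tiles of level $n$.

The rest of $S^2$ lies in $B_{n+1}\cup F^{-n}(\Delta)$. On $B_{n+1}$ the two maps are equal. In a Fatou component of $Q$, the maps $\phi$ and $\Phi$ are bounded holomorphic functions in the normalization \eqref{normal}. We have just seen that their difference tends to zero on the boundary of $F^{-n}(\Delta)$. So they are equal by the maximum principle. This completes the proof.\qed

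\section{The mating without local connectivity}

Let $\theta$ be any irrational number. Take $G_k\to G$ as in Section 2, with $G_k=P_k$ if $c=0$. We pass to subsequences freely. By the Main Theorem, each $G_k$ is a mating. Let $\Phi_k:S^2\to\EC$ be its semi-conjugacy. Its fibers are connected, so preimages of connected sets are connected.

On a compact subset of a bounded Fatou component of $P$ or $Q$, the map $\Phi_k$ is, for large $k$, one of finitely many lifts of the conformal conjugacy on the Siegel disk or on $\Delta$. So we may assume that $\Phi_k$ converges locally uniformly in the interiors of $K(P)$ and $K(Q)$. The limit is injective and conformal, with values in $\bigcup_nG^{-n}(X_G\cup\Delta_G)$.

\subsection{The exceptional angles}
The \emph{wake} of a drop of $P_k$ is the open interval of angles cut off by the two rays at its root. The wake of the first drop is a half circle, and all other wakes are its iterated preimages under doubling. We use the following facts from \cite{BS94} (see also \cite{YZ01}). As $k\to\infty$, this half circle converges to a half circle with irrational endpoints. The angles whose orbits never enter the open limit half circle form a Cantor set $\mathcal S$, on which doubling is an at most two-to-one extension of the rotation by $\theta$.

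The iterated preimages of the limit half circle are again called wakes. An angle whose orbit avoids $\mathcal S$ lies in infinitely many nested wakes.

Let $\gamma(t)$ be the landing point of $R_{-t}(Q)$. Put
$$\mathcal B=\bigcup_nQ^{-n}(\gamma(\mathcal S)),\qquad
\mathcal E=\{y\in J(Q):\omega(y)\subset\mathcal B\},\qquad
\Theta=\{t:\gamma(t)\notin\mathcal E\},$$
where $\omega(y)$ is the limit set of the orbit of $y$. The set $\mathcal E$ is completely invariant. It contains $\mathcal B$, and it contains no preperiodic point.

\begin{lem}\label{dimension}
The complement of $\Theta$ has Hausdorff dimension zero.
\end{lem}

\begin{proof}
Let $t\notin\Theta$. Every invariant measure on $\omega(t)$ is carried by $\gamma^{-1}(\mathcal B)$, and hence by the compact invariant set $\gamma^{-1}(\gamma(\mathcal S))$. This set has zero entropy, because $\mathcal S$ has zero entropy and $\gamma$ has uniformly finite fibers. By \cite[Theorem 2]{Bow73}, the points whose orbit has a limit measure of zero entropy form a set of zero entropy. For the doubling map this means Hausdorff dimension zero.
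\end{proof}

\subsection{Limits of drops and of rational rays}
We may assume that the $\Phi_k$-image of the drop with any given wake converges. For generation $n$, this \emph{limit drop} is a component of $G^{-(n-1)}(X_G')$, where $X_G'$ is the image of $X_G$ under the deck involution. Since $G$ is injective on $X_G$, the sets $X_G$ and $X_G'$ meet only at the critical point. So a limit drop is a full continuum, disjoint from $A_G$, which meets $G^{-(n-1)}(X_G)$ only at its root. The critical point is not periodic, so this root differs from the root of the parent. Therefore
\begin{equation}\label{deep}
\text{a limit drop avoids }G^{-j}(X_G)\text{ if its parent has generation greater than }j.
\end{equation}

\begin{lem}\label{rational}
For each preperiodic $y\in J(Q)$, the points $\Phi_k(y)$ converge to a point $z_y$ whose orbit avoids $X_G$. The map $y\mapsto z_y$ is injective.

If $\gamma(t)=y$ and $\varepsilon>0$, there is $n$ such that, for all large $k$, the drops of generation at least $n$ whose wakes contain $t$ are mapped by $\Phi_k$ within $\varepsilon$ of $z_y$. The same holds for the part outside $F^{-n}(\Delta)$ of a preperiodic internal ray landing at $y$.
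\end{lem}

\begin{proof}
Let $t$ have period $p$. The sequence of wakes containing $t$ is the same for all large $k$. The corresponding limit drops form a chain, which $G^p$ shifts by a fixed number of places. By \eqref{deep} and Lemma \ref{classical}, their diameters tend to zero. As in Lemma \ref{graph}, the chain converges to a fixed point $z$ of $G^p$.

Pulling back a path which follows one period of the chain gives an invariant path landing at $z$. By the Snail Lemma \cite[\S16]{Mil06} and Lemma \ref{algebraic}, $z$ is repelling. For large $k$, one full period of the chain of $G_k$ lies in a small disk about $z$, and the rest is obtained from it by the contracting inverse branch. This proves the convergence statements for periodic $t$, with $z_y=z$. The argument for internal rays is the same. The preperiodic case follows by taking preimages.

Suppose that $z\in X_G$. Let $x_k\in X_{G_k}$ be a point closest to the repelling point $\Phi_k(y)\notin X_{G_k}$. Then $x_k\to z$. Its preimage under $G_k^p$ in $X_{G_k}$ also tends to $z$, because $G$ is injective on $X_G$. That preimage is given by the contracting branch, so it is closer to $\Phi_k(y)$ than $x_k$ is. This contradiction shows that the orbits avoid $X_G$.

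Distinct periodic points cannot collide at a repelling point. For injectivity in general, use induction on the larger preperiod. If $z_y=z_{y'}$ and $y\ne y'$, induction gives $y'=-y$. Then $z_y$ is fixed by the deck involution, so it is the critical point outside $X_G$. Thus $z_{Q(y)}=z_c$. By Lemma \ref{algebraic}, the preperiod of $c$ is at most that of $Q(y)$. Induction gives $Q(y)=c$, so $y=0=y'$, a contradiction.
\end{proof}

\subsection{Convergence of the semi-conjugacies}
Construct the graph of \S4.1 for each $F_k$, using the same angles. The part of a tile in the $Q$-hemisphere does not depend on $k$, and we use it to label the tile. Its intersection with $K(Q)$ becomes uniformly small as the level grows, by Lemma \ref{classical}. The rest of the tile consists of sectors between consecutive rays of the graph. For $y\in J(Q)$, let $N^n_k(y)\subset S^2$ be the union of the closed tiles of level $n$ which contain $y$. It contains a neighborhood of $y$ which is independent of $k$.

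\begin{lem}\label{tiles}
Let $y\in J(Q)\setminus\mathcal B$ and $j\ge0$. For every sufficiently large $n$, the following holds for all large $k$.
\begin{enumerate}
\item The boundary circuit of each tile in $N^n_k(y)$ splits into a number of paths which is bounded independently of $k$. Each path is mapped by $\Phi_k$ into one of finitely many fixed disks to which Lemma \ref{classical} applies for $G$.
\item $N^n_k(y)$ is disjoint from $P_k^{-j}(X_k)$. Every limit point of $\Phi_k(\partial N^n_k(y))$ lies in a limit drop disjoint from $G^{-j}(X_G)$, or lies in an attracting basin, or equals $z_{y'}$ for a preperiodic point $y'\ne y$ of $N^n_k(y)\cap J(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each of the finitely many angles of $y$ lies in infinitely many wakes. For each angle, choose a wake whose drop has a parent of generation greater than $j$. For large $n$, all angles of the tiles containing $y$ lie compactly in these wakes, by the continuity of $\gamma$. So for large $k$, their sectors lie in the corresponding regions of the $P_k$-plane. By \eqref{deep}, the drops met by their boundaries have limits disjoint from $G^{-j}(X_G)$.

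The boundary of such a tile has three kinds of pieces. There are pieces of finitely many drops, whose images converge into full continua disjoint from $X_G\cup A_G$. There are stars, together with the ends of their arcs $\beta_t$ and of their internal rays. By Lemma \ref{rational}, these are mapped into small disks about the points $z_{y'}$. Finally, there are compact arcs in the Fatou components of $Q$, away from $A$, on which $\Phi_k$ converges uniformly.

This gives (1). It also gives (2), because a star centered at $y$ itself lies in the interior of $N^n_k(y)$, together with the ends of its arcs.
\end{proof}

\begin{lem}\label{limit}
Let $y\in J(Q)\setminus\mathcal E$. Then $\Phi_k(x_k)$ tends to one and the same point $z$ for all sequences $x_k\to y$. The point $z$ lies neither in $\bigcup_jG^{-j}(X_G)$ nor in an attracting basin. For every large $n$, there is a disk about $z$ whose preimage under $\Phi_k$ lies in $N^n_k(y)$ for all large $k$.
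\end{lem}

\begin{proof}
Choose $y^*\in\omega(y)\setminus\mathcal B$, and fix $n$ as in Lemma \ref{tiles} for $y^*$ and $j=0$. For infinitely many $m$, the map $F_k^m$ sends every tile $T$ of $N^{n+m}_k(y)$ homeomorphically onto a tile of $N^n_k(y^*)$. If $m$ is large, the pullbacks by $G^m$ of the disks in Lemma \ref{tiles}(1) are small. The same is then true for $G_k^m$ when $k$ is large. So $\Phi_k(\partial T)$ lies in a small disk.

The preimage under $\Phi_k$ of the complement of that disk is connected and avoids $\partial T$. It meets $X_k$, since $X_{G_k}$ has definite diameter. So it avoids $T$, and $\Phi_k(T)$ is small. Thus, for each $\varepsilon>0$, a fixed neighborhood of $y$ has image of diameter less than $\varepsilon$ for all large $k$. That neighborhood contains preperiodic points, at which $\Phi_k$ converges. This proves the first assertion.

Attracting basins persist under perturbation and $\Phi_k(y)\in J(G_k)$, so $z$ is not in an attracting basin. If $z$ lies in some $G^{-j}(X_G)$, fix this $j$; otherwise take $j=0$. There is at most one preperiodic $y'$ with $z_{y'}=z$. If $y'\ne y$, it is outside $N^n_k(y)$ for large $n$.

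By Lemma \ref{tiles}(2), for each large $n$ some disk about $z$ avoids $\Phi_k(\partial N^n_k(y))$ for all large $k$. Its preimage is connected and contains $y$, so it lies in $N^n_k(y)$. In particular the disk avoids $G_k^{-j}(X_{G_k})$. These sets converge to $G^{-j}(X_G)$, so $z\notin G^{-j}(X_G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The map $G$ is given by Theorem \ref{candidate}, and (1) follows from Lemma \ref{dimension}. By Lemma \ref{limit}, the maps $\Phi_k$ converge on $K(Q)\setminus\mathcal E$ to a continuous map $\Phi$. The last assertion of that lemma shows that $\Phi$ is injective there. Its image is disjoint from the image of the interior of $K(P)$.

Let $t\in\Theta$. The set $\omega(t)$ is not contained in the grand orbit of $\mathcal S$, so $t$ also belongs to the set $\Theta$ defined for $c=0$. In that case $G=P$, and the limit map on the unit disk is the inverse B\"ottcher map of $P$, in the coordinate $1/z$. Its continuity and injectivity show that $R_t(P)$ lands at a point $x_t$, and that these points are distinct. This proves (2). Lemma \ref{limit} for $c=0$ gives more. For each wake containing $t$, a fixed neighborhood of $x_t$ lies in the corresponding closed region of the $P_k$-plane for all large $k$.

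Return to the given $Q$. We claim that $\Phi_k(x_k)\to\Phi(\gamma(t))$ whenever $x_k$ tends to a point of $R_t$. At the endpoint $\gamma(t)$, this is Lemma \ref{limit}. At an interior point of $R_t$, the point $x_k$ lies on a joined ray of $F_k$ with angle $t_k\to t$, and $\Phi_k(x_k)=\Phi_k(\gamma(t_k))$. At the endpoint $x_t$, the point $x_k$ lies on a closed ray or in a drop whose angles belong to an arbitrarily short wake about $t$. The images of these closed rays are near $\Phi(\gamma(t))$. The images of the drops are too, because they are Jordan disks with boundaries among those points, and their interiors avoid $X_{G_k}$. This proves the claim.

We have shown that $\Phi_k(x_k)$ converges whenever $x_k\to x\in S^*$, to a limit $\Phi(x)$ which depends only on $x$. Hence $\Phi$ is continuous on $S^*$ and $G\circ\Phi=\Phi\circ F$. It is conformal in the two interiors and constant on each $R_t$, $t\in\Theta$. By the injectivity proved above, it makes no further identifications. This is (3).
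\end{proof}

\end{document}
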